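\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Sharp convergence rates of the moment-SOS hierarchy on compact semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The moment-SOS hierarchy bounds the minimum of a polynomial on a compact semialgebraic set by semidefinite programs of growing degree $r$.
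For general sets, the known error bounds decay like a power of $r$ whose exponent depends on a \L ojasiewicz inequality for the constraints and can be arbitrarily small.
We show that this dependence is unnecessary.
The error is $O(\log^4 r/r^2)$ for every Archimedean quadratic module and $O(\log^2 r/r^2)$ for every preordering of a compact set.
One problem in three variables attains both rates, logarithms included.
For objectives of growing degree, we prove a bound of Wasserstein-1 type and of order $\log^2 r/r$.
\end{abstract}

\section*{Introduction}

Minimising a polynomial under polynomial constraints is a common model in control, combinatorial optimisation and signal processing.
Lasserre's moment-SOS hierarchy \cite{Las01} relaxes such a problem to a sequence of semidefinite programs.
Probability measures on the feasible set are replaced by linear functionals on the polynomials of degree at most $r$ whose moment and localising matrices are positive semidefinite.
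Dually, one looks for the largest lower bound that is certified by weighted sums of squares of degree $r$.
The weights are either the constraints themselves, which gives a quadratic module, or all their products, which gives a preordering.
The theorems of Putinar \cite{Put93} and Schm\"udgen \cite{Sch91} guarantee convergence as $r\to\infty$.
In this paper we determine how fast the convergence is in the worst case.

\paragraph{Related work}
The first general rates were $O(r^{-1/c})$ for preorderings \cite{Schw04} and $O((\log r)^{-1/c})$ for quadratic modules \cite{NS07}, where $c$ depends on the constraints.
Baldi and Mourrain \cite{BM23} obtained a polynomial rate for quadratic modules.
In terms of the \L ojasiewicz exponent $\lambda\ge1$ of the constraints, it was improved to $O(r^{-1/(7\lambda+3)})$ in \cite{BMP25}, and Tran and Toh \cite{TT25} proved $O(r^{-1/\lambda})$ for preorderings.
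To the best of our knowledge, the exponent in every general multivariate bound tends to zero as $\lambda$ grows.
The rate $O(r^{-2})$ is known for the preorderings of the sphere, the box, the ball and the simplex \cite{FF21,LS23,Slo22}, and the quadratic module of the box is studied in \cite{BS24,GKV25}.
In the other direction, Stengle \cite{Ste96} gave a univariate example with error at least $c\,r^{-2}$ and at most $C\log^2 r/r^{2}$.
The survey \cite{LS24} discusses the gap between the upper and lower bounds.

\paragraph{Contributions}
Our bound for objectives of growing degree uses an idea of Catala, Hockmann, Kunis and Wageringel \cite{CHKW22}.
They test the moment matrix of a measure with a localised kernel, which approximates the measure in the Wasserstein-1 distance.
They also test it with the product of such a kernel and a polynomial vanishing on the support.
This gives decay off the support at a rate that does not depend on the geometry of the support \cite[Thms.~2.5 and~3.8]{CHKW22}.
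We carry this over to functionals that need not come from a measure.
A Positivstellensatz identity takes the place of the vanishing polynomial, and the kernel has exponentially small tails.
The degeneracy of the constraints then enters only through the logarithm of the size of the identity, as it does in our bounds for fixed degree.

Section~\ref{sec:cert} provides the identities.
Its main step, Lemma~\ref{le:mult}, moves products of constraints into the quadratic module by a multiplier of logarithmic degree.
Section~\ref{sec:loc} contains the upper bounds.
Theorem~\ref{thm:main} proves the rates
\[
 O\!\left(\frac{\log^4 r}{r^2}\right)\ \text{for quadratic modules},\qquad
 O\!\left(\frac{\log^2 r}{r^2}\right)\ \text{for preorderings},
\]
without any constraint qualification and uniformly over objectives of a fixed degree.
Theorem~\ref{thm:lip} lets this degree grow almost linearly in $r$.
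Finally, Theorem~\ref{thm:lower} shows that both displayed rates are attained.
In particular, the rate $O(r^{-2})$ of the model cases is false in general.

\section{Preliminaries}\label{sec:pre}

Let $g_1,\dots,g_m\in\R[x_1,\dots,x_n]$ and suppose that $S=\{x\in\R^n: g_1(x)\ge0,\dots,g_m(x)\ge0\}$ is not empty.
We write $\Sigma$ for the sums of squares of polynomials and $g_I=\prod_{i\in I}g_i$ for $I\subseteq\{1,\dots,m\}$.
The truncated quadratic module and preordering are
\[
 \QQ_r=\Big\{\sigma_0+\sum_{i=1}^m\sigma_ig_i\Big\},\qquad
 \TT_r=\Big\{\sum_{I}\sigma_Ig_I\Big\},
\]
where all $\sigma_i,\sigma_I\in\Sigma$ and every summand has degree at most $r$.
We treat both cases at once and set
\[
 (\MM,\kappa)=(\QQ,2)\qquad\text{or}\qquad(\MM,\kappa)=(\TT,1).
\]
Each $\MM_r$ is a convex cone, and $\sigma\MM_r\subseteq\MM_{r+\deg\sigma}$ for $\sigma\in\Sigma$.
Our only assumption is that
\begin{equation}\label{eq:arch}
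 1-|x|^2\in\MM_{\ell_0}\quad\text{for some }\ell_0\ge2,
\end{equation}
where $|\cdot|$ is the Euclidean norm.
Up to a dilation, this is the usual Archimedean condition.
For $\MM=\TT$ it holds, again up to a dilation, whenever $S$ is compact \cite{Sch91}.

For a polynomial $f$, the quantities to be compared are
\[
 f_{\min}=\min_{x\in S}f(x)\qquad\text{and}\qquad f_r=\sup\{t\in\R: f-t\in\MM_r\}\le f_{\min}.
\]
A \emph{pseudo-moment functional} of degree $r$ is a linear functional $L$ on the polynomials of degree at most $r$ with $L(1)=1$ and $L\ge0$ on $\MM_r$.
It satisfies $L(f)\ge f_r$.
We put $B=[-1,1]^n\supseteq S$ and $\|p\|=\max_B|p|$.
The letters $c,C$ denote positive constants that may change from line to line.
They depend only on $g_1,\dots,g_m$ and, if the statement fixes a degree $d$, on $d$.

The Chebyshev polynomials satisfy $|T_N|\le1$ on $[-1,1]$ and
\begin{equation}\label{eq:cheb}
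 T_N(t)\ge\tfrac12(1+2\sqrt\eps)^N\ge\tfrac12\mathrm{e}^{N\sqrt\eps}
 \qquad\text{for }t\ge1+2\eps,\ 0<\eps\le1 .
\end{equation}
By the theorem of Luk\'acs \cite[Thm.~1.21.1]{Sze75}, a univariate polynomial $\theta\ge0$ on $[a,b]$ can be written as $(t-a)s_1+(b-t)s_2$ with sums of squares $s_1,s_2$ of degree at most $\deg\theta$.
(For even degree, use that $1$ and $(t-a)(b-t)$ are of this form.)
Hence, for every polynomial $u$,
\begin{equation}\label{eq:lukacs}
 u-a,\ b-u\in\MM_\ell\quad\text{and}\quad\theta\ge0\text{ on }[a,b]
 \qquad\Longrightarrow\qquad\theta(u)\in\MM_{\ell+\deg\theta\cdot\deg u}.
\end{equation}
We also need certified bounds for arbitrary polynomials.
The Chebyshev expansion in part (i) below is used in the same way in \cite{GKV25}.

\begin{lemma}\label{le:bound}
If $\deg p\le k$ with $k\ge1$, then
\[
 \textup{(i)}\quad(2k+2)^{n/2}\|p\|\pm p\in\MM_{2k+\ell_0},\qquad\qquad
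 \textup{(ii)}\quad3\|p\|\pm p\in\MM_{Ck\log(k+1)}.
\]
\end{lemma}
\begin{proof}
We have $1-x_i^2\in\MM_{\ell_0}$, and $1-T_j(t)^2$ equals $1-t^2$ times a square.
For $T_\alpha=\prod_iT_{\alpha_i}(x_i)$ with $\sum_i\alpha_i\le k$, telescoping therefore gives $1-T_\alpha^2\in\MM_{2k+\ell_0}$.
Thus $2(1\pm T_\alpha)=(1\pm T_\alpha)^2+1-T_\alpha^2\in\MM_{2k+\ell_0}$.
The expansion $p=\sum_\alpha c_\alpha T_\alpha$ has at most $(k+1)^n$ terms, and Parseval's identity yields $\sum_\alpha c_\alpha^2\le2^n\|p\|^2$.
Hence $\sum_\alpha|c_\alpha|\le(2k+2)^{n/2}\|p\|$, which proves (i).

For (ii) let $\|p\|=1$.
The Taylor polynomial $s$ of degree $J$ of $\sqrt{2+t}$ at $0$ satisfies $|2+t-s(t)^2|\le5\cdot2^{-J}$ on $[-1,1]$.
So $h=2+p-s(p)^2$ has degree at most $2Jk$ and $\|h\|\le5\cdot2^{-J}$.
Choose $J\le C\log(k+1)$ with $5\cdot2^{-J}(4Jk+2)^{n/2}\le1$.
Then (i) gives $3+p=s(p)^2+(1+h)\in\MM_{4Jk+\ell_0}$, and the same argument applies to $-p$.
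\end{proof}

\section{Certificates}\label{sec:cert}

In this section we certify positivity with the help of a denominator and control the degree and the size of that denominator.
Two classical results are used.
The \emph{finiteness theorem} \cite[Thm.~2.7.2]{BCR98} states that a closed semialgebraic set is a finite union of sets of the form $\{b_1\ge0,\dots,b_l\ge0\}$ with polynomials $b_j$.
The \emph{Positivstellensatz} of Krivine and Stengle \cite[Thm.~4.4.2]{BCR98} states that if $\{p_1\ge0,\dots,p_l\ge0,\ h\ne0\}$ is empty, then $-h^{2j}$ lies in the preordering generated by $p_1,\dots,p_l$ for some $j\in\N$.

For $d\in\N$, let $\mathcal P_d$ be the set of polynomials $f$ with $\deg f\le d$, $\|f\|\le1$ and $f\ge0$ on $S$.

\begin{lemma}\label{le:psatz}
Let $d\in\N$.
There are $\nu\in\N$ and $C$ such that, for all $f\in\mathcal P_d$ and $0<\eta\le\frac12$,
\begin{equation}\label{eq:psatz}
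 (f+\eta)A_0=\eta^\nu+\sum_I\sigma_Ig_I
\end{equation}
for some $A_0,\sigma_I\in\Sigma$ whose degrees and norms are at most $C$.
\end{lemma}
\begin{proof}
Write $f_a$ for the polynomial with coefficient vector $a$.
The set $\{a:f_a\in\mathcal P_d\}$ is compact, and it is semialgebraic by the Tarski--Seidenberg theorem.
By the finiteness theorem it suffices to treat the vectors $a$ in one compact subset $\{b_1\ge0,\dots,b_l\ge0\}$ of it.

Let $\widetilde\TT\subset\R[x,a,h]$ be the preordering generated by the $g_i(x)$, the $b_i(a)$ and a new variable $h$, and put $F=f_a(x)+h$.
There is no point at which all these generators are non-negative, $-F\ge0$ and $h\neq0$.
The Positivstellensatz thus gives $Fs=h^{2j}+s'$ with $s,s'\in\widetilde\TT$.
It follows that $Fs^2\in\widetilde\TT$ and $F^2s^2\in h^{4j}+\widetilde\TT$.
Therefore
\[
 (F+h)\,s^2(1+F^2)=(1+F^2)Fs^2+hs^2+hF^2s^2\in h^{4j+1}+\widetilde\TT .
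\]
Fix one representation of this kind and substitute the given $a$ and $h=\eta/2$.
The generators $b_i(a)$ and $h$ become non-negative numbers.
Degrees and norms stay bounded, because $(a,h)$ ranges over a compact set.
Finally $(\eta/2)^{4j+1}\ge\eta^{\nu}$ for $\nu\ge8j+2$, and the difference is absorbed into $\sigma_\emptyset$.
\end{proof}

This is all that is needed for preorderings.
For quadratic modules, the products $g_I$ in \eqref{eq:psatz} have to be removed.
We first bound a product from below by a sum of univariate polynomials.

\begin{lemma}\label{le:sep}
For every $j\in\N$ there are univariate polynomials $\psi_1,\dots,\psi_j$ with $\psi_i(1)=1/j$ such that $X_1\cdots X_j-\sum_{i}\psi_i(X_i)$ is a sum of squares.
\end{lemma}
\begin{proof}
Put $t_i=X_i-1$.
Let $\mathcal C$ be the convex cone of all $\sigma+\sum_i\varphi_i(t_i)$ with $\sigma\in\Sigma$ and $\varphi_i(0)=0$.
We claim that $\mathcal C$ contains every non-constant monomial in $t$ with either sign.
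This is clear if only one variable occurs.
Otherwise write the monomial as $ab$, where the non-constant monomials $a,b$ each involve fewer variables, and use induction and $\pm2ab=(a\pm b)^2-a^2-b^2$.
Hence $\prod_i(1+t_i)-1\in\mathcal C$, and we take $\psi_i(X)=1/j+\varphi_i(X-1)$.
\end{proof}

This lower bound is useful only near $X=(1,\dots,1)$.
The next lemma averages it over logarithmically many scales.

\begin{lemma}\label{le:mult}
Let $R\ge3$.
There is an even univariate polynomial $w$ with $w(0)=1$, coefficients in $[0,1]$ and degree at most $C\log R$ such that, for $1\le j\le m$,
\[
 \prod_{i=1}^jw(v_i)\,v_i=s_0+\sum_{i=1}^js_i\,\theta_i(v_i).
\]
Here the $s_i\in\R[v_1,\dots,v_j]$ are sums of squares, the univariate polynomials $\theta_i$ are non-negative on $[1,R]$, all degrees are at most $C\log R$, and $C$ depends only on $m$.
\end{lemma}
\begin{proof}
Let $\gamma\in(0,1]$ be a constant, to be chosen in terms of $m$.
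Put $N=\lceil\gamma^{-1}\log R\rceil$ and
\[
 \omega_p(v)=\mathrm{e}^{-\gamma p^2}v^{2p},\qquad w(v)=\sum_{p=0}^N\mathrm{e}^{-\gamma p}\omega_p(v).
\]
Then
\[
 \prod_{i=1}^jw(v_i)v_i=\sum_{p_1,\dots,p_j=0}^N\ \prod_{i=1}^j\omega_{p_i}(v_i)\cdot\prod_{i=1}^j\big(\mathrm{e}^{-\gamma p_i}v_i\big).
\]
Each $\omega_p$ is a square.
Applying Lemma~\ref{le:sep} with $X_i=\mathrm{e}^{-\gamma p_i}v_i$ to every summand gives the asserted form with
\[
 s_i=\prod_{l\ne i}\sum_{p=0}^N\omega_p(v_l),\qquad
 \theta_i(v)=\sum_{p=0}^N\omega_p(v)\,\psi_i(\mathrm{e}^{-\gamma p}v),\qquad i=1,\dots,j.
\]
It remains to show that $\theta_i\ge0$ on $[1,R]$.
Write $v=\mathrm{e}^{\gamma p_*}$ with $p_*\in[0,N]$, and put $t_p=\sqrt\gamma\,(p-p_*)$.
Completing the square gives
\[
 \mathrm{e}^{-\gamma p_*^2}\,\theta_i(v)=\sum_{p=0}^N\mathrm{e}^{-t_p^2}\,\psi_i\big(\mathrm{e}^{-\sqrt\gamma\,t_p}\big).
\]
By the mean value theorem, $\psi_i(\mathrm{e}^{-\sqrt\gamma t})\ge1/m-b\sqrt\gamma\,|t|\mathrm{e}^{b|t|}$ for all $t\in\R$, where $b$ depends only on $m$.
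The points $t_p$ have spacing $\sqrt\gamma$.
Since $N\ge\gamma^{-1/2}$, at least $\gamma^{-1/2}/2$ of them lie in $[-1,1]$, and every unit interval contains at most $2\gamma^{-1/2}$ of them.
Hence
\[
 \sum_p\mathrm{e}^{-t_p^2}\ge\frac1{2\mathrm{e}\sqrt\gamma},\qquad
 \sum_p|t_p|\,\mathrm{e}^{b|t_p|-t_p^2}\le\frac{b'}{\sqrt\gamma},
\]
where $b'$ depends only on $b$.
Thus $\mathrm{e}^{-\gamma p_*^2}\theta_i(v)\ge(2\mathrm{e}m\sqrt\gamma)^{-1}-bb'$, which is positive for small $\gamma$.
\end{proof}

\begin{thm}\label{thm:cert}
Let $d\in\N$, $f\in\mathcal P_d$ and $0<\eta\le\frac12$.
There are $A\in\Sigma$, $\ell\ge\deg A$ and $\Omega\ge1$ with
\[
 (f+\eta)A-1\in\MM_\ell,\qquad\Omega-A\in\MM_\ell,\qquad
 \ell\le C\log\frac1\eta,\qquad\log\Omega\le C\log^\kappa\frac1\eta .
\]
\end{thm}
\begin{proof}
By Lemma~\ref{le:bound}, it suffices to find $A\in\Sigma$ that satisfies the first inclusion and has $\deg A\le C\log(1/\eta)$ and $\log\|A\|\le C\log^\kappa(1/\eta)$.
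For $\MM=\TT$ we take $A=\eta^{-\nu}A_0$ from Lemma~\ref{le:psatz}.

Now let $\MM=\QQ$.
For $0<\delta\le1$ write
\[
 \sum_I\sigma_Ig_I=\sum_I\sigma_I\prod_{i\in I}(g_i+\delta)-\delta E .
\]
The polynomial $E$ has degree and norm at most $C$, uniformly in $f,\eta,\delta$.
By Lemma~\ref{le:bound} there is a constant $C_1\ge1$ such that $C_1-E$ and all $C_1-g_i$ lie in $\QQ_C$.
We choose $\delta=\eta^\nu/(2C_1)$, so that \eqref{eq:psatz} becomes
\begin{equation}\label{eq:shift}
 (f+\eta)A_0=\frac{\eta^\nu}2+\delta(C_1-E)+\sum_I\sigma_I\prod_{i\in I}(g_i+\delta).
\end{equation}
Put $v_i=1+g_i/\delta$ and $R=1+C_1/\delta\ge3$.
Then $v_i-1$ and $R-v_i$ lie in $\QQ_C$, and $\log R\le C\log(1/\eta)$.
With $w$ from Lemma~\ref{le:mult}, let $W=\prod_{i=1}^mw(v_i)\in1+\Sigma$.
That lemma and \eqref{eq:lukacs} show that, for every $I$,
\[
 W\prod_{i\in I}(g_i+\delta)=\delta^{|I|}\prod_{i\notin I}w(v_i)\prod_{i\in I}w(v_i)v_i\ \in\ \QQ_{C\log R}.
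\]
Multiplying \eqref{eq:shift} by $2\eta^{-\nu}W$, we see that $A=2\eta^{-\nu}A_0W$ satisfies $(f+\eta)A-1\in\QQ_{C\log R}$.
Finally $\deg W\le C\log R$, and $\|v_i\|\le CR$ gives $\|W\|\le\exp(C\log^2R)$.
\end{proof}

\section{Localisation}\label{sec:loc}

We now remove the denominator $A$ by multiplying the certificate with a localised square.
For objectives of fixed degree, the kernel is a function of the objective.
For growing degree, it is a function of the space variable.

\subsection{Fixed degree}

\begin{thm}\label{thm:main}
Assume \eqref{eq:arch} and let $d\in\N$.
There is a constant $C$ such that every polynomial $f$ of degree at most $d$ satisfies
\[
 f_{\min}-f_r\le C\,\|f\|\left(\frac{\log^\kappa r}{r}\right)^2\qquad\text{for all }r\ge C.
\]
Moreover, if $f_{\min}>0$, then $f\in\MM_r$ for all $r\ge C\sqrt{\|f\|/f_{\min}}\;\log^\kappa(2\|f\|/f_{\min})$.
\end{thm}
\begin{proof}
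First let $f\in\mathcal P_d$ and $0<\eta\le\frac12$, and put $F=(f+\eta)/6$.
We apply Lemma~\ref{le:bound}(ii) and Theorem~\ref{thm:cert}, and multiply $A$ and $\Omega$ by $6$.
This gives
\[
 1-F,\quad1+F,\quad FA-1,\quad\Omega-A\quad\in\ \MM_\ell
\]
with $A\in\Sigma$, $\deg A\le\ell\le C\log(1/\eta)$ and $\log\Omega\le C\log^\kappa(1/\eta)$.
Our kernel is the square
\[
 P(t)=\frac\eta\Omega\,T_N(1-2t)^2,\qquad N=\left\lceil\frac{\log(4\Omega/\eta)}{2\sqrt\eta}\right\rceil .
\]
We have $P\le\eta/\Omega$ on $[0,1]$, and \eqref{eq:cheb} gives $P\ge1$ on $[-1,-\eta]$.
Hence both $t+\eta+P(t)$ and $\eta/\Omega-tP(t)$ are non-negative on $[-1,1]$.
Now consider the identity
\begin{equation}\label{eq:identity}
 F+2\eta=\big[F+\eta+P(F)\big]+P(F)\,(FA-1)+A\Big[\frac\eta\Omega-FP(F)\Big]+\frac\eta\Omega\,(\Omega-A).
\end{equation}
The two square brackets lie in $\MM_{\ell+(2N+1)d}$ by \eqref{eq:lukacs}, and $P(F)$ and $A$ are sums of squares.
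So all four terms lie in $\MM_{2\ell+(2N+1)d}$.
We conclude that, for a constant $C_2\ge1$,
\begin{equation}\label{eq:degree}
 f+13\eta\in\MM_r\qquad\text{whenever }r\ge C_2\,\eta^{-1/2}\log^\kappa(1/\eta).
\end{equation}

For a general $f\ne0$ we apply \eqref{eq:degree} to $(f-f_{\min})/(2\|f\|)\in\mathcal P_d$.
The choice $\eta=(4C_2\log^\kappa r/r)^2$ is admissible for large $r$, since then $\log(1/\eta)\le2\log r$.
This proves the first claim.
The choice $\eta=f_{\min}/(26\|f\|)$ proves the second.
\end{proof}

\begin{corollary}\label{cor:moments}
Let $d\in\N$ and $r\ge C$.
For every pseudo-moment functional $L$ of degree $r$ there is a probability measure $\mu$ on $S$ with
\[
 \Big|L(f)-\int f\diff\mu\Big|\le C\,\|f\|\left(\frac{\log^\kappa r}{r}\right)^2\qquad\text{for all $f$ with }\deg f\le d .
\]
\end{corollary}
\begin{proof}
The functionals $f\mapsto\int f\diff\mu$ form a compact convex subset of the dual of the polynomials of degree at most $d$.
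If $L$ has distance more than $\eps$ from this set, separation gives an $f$ with $\|f\|=1$ and $f_r\le L(f)<f_{\min}-\eps$.
Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
Several ingredients of the proof have precedents.
Passing from an identity $FA\in1+\MM$ to a representation without denominator is the route of the algebraic proofs of the theorems of Schm\"udgen and Putinar \cite{BW01,PD01}.
Stengle \cite{Ste96} obtained his upper bound by univariate polynomial approximation.
Needle polynomials composed with the objective give the rate $\log^2r/r^2$ for the measure-based \emph{upper} bounds on $f_{\min}$ in \cite{LS21}.
The point of \eqref{eq:identity} is that its degree depends only logarithmically on $\Omega$.
The exponent $\nu$ of Lemma~\ref{le:psatz} therefore affects the constant and not the rate.
\end{remark}

\subsection{Growing degree}

The constant in Theorem~\ref{thm:main} depends on $d$ in a way that we do not quantify.
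The next result is uniform in the degree.
Let $\Lip(f)$ denote the Euclidean Lipschitz constant of $f$ on $2B=[-2,2]^n$.

\begin{thm}\label{thm:lip}
Assume \eqref{eq:arch}.
There is a constant $C$, depending only on $g_1,\dots,g_m$, such that for all $r\ge C$ and all $f$ with $\deg f\le r/(C\log r)$,
\[
 f_{\min}-f_r\le C\Lip(f)\,\frac{\log^\kappa r}{r}.
\]
\end{thm}
\begin{proof}
Let $r$ be large, $N=\lfloor r/10\rfloor$ and $\rho=C_3\log^\kappa r/r$, where $C_3\ge1$ is fixed below.
Define
\[
 k(t)=\tau\,T_N\Big(1+\frac{\rho^2-t}{8n}\Big)^2,\qquad K_y(x)=k(|x-y|^2),
\]
with $\tau>0$ chosen such that $\int_{|z|\le\rho}k(|z|^2)\diff z=1$.
Then $0\le k\le\tau$ on $[\rho^2,16n]$.
Applying \eqref{eq:cheb} for $|z|\le\rho/2$ gives $\tau\le C\rho^{-n}\mathrm{e}^{-cN\rho}$.

We first bound the kernel away from $S$.
Let $y\in2B$ with $\dist(y,S)\ge2\rho$, and put $u=|x-y|^2$.
Both $u$ and $16n-u=|x+y|^2+2(1-|x|^2)+(16n-2-2|y|^2)$ lie in $\MM_{\ell_0}$.
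We apply Theorem~\ref{thm:cert} to $(u-4\rho^2)/(9n)\in\mathcal P_2$ with $\eta=\rho^2/(3n)$.
With $G=(u-\rho^2)/(9n)$, we obtain $GA-1\in\MM_\ell$ and $\Omega-A\in\MM_\ell$.
Here $\ell\le C\log r$, and we may take $\Omega=\exp(C\log^\kappa r)$, with constants independent of $y$ and $C_3$.
Since $(t-\rho^2)k(t)/(9n)\le2\tau$ on $[0,16n]$, it follows from \eqref{eq:lukacs} that
\begin{equation}\label{eq:far}
 2\tau\Omega-K_y=K_y\,(GA-1)+A\,(2\tau-GK_y)+2\tau\,(\Omega-A)\ \in\ \MM_r .
\end{equation}

Now assume without loss of generality that $f_{\min}=0$ and $\Lip(f)=1$, and put $h=f+2\rho$.
Then $|h|\le C$ on $2B$, and $h(y)<0$ for $y\in2B$ implies $\dist(y,S)\ge2\rho$.
By \eqref{eq:far}, we have $h(y)K_y+C\tau\Omega\in\MM_r$ for every $y\in2B$.
A convex set in a finite-dimensional space contains the barycentre of every probability measure on it.
Hence
\[
 H+C\tau\Omega\in\MM_r,\qquad H=\int_{2B}h(y)K_y\diff y .
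\]
We compare $H$ with $h_\rho(x)=\int_{|z|\le\rho}k(|z|^2)h(x-z)\diff z$.
This is a polynomial of degree at most $\deg f$, and it satisfies $\|h-h_\rho\|\le\rho$ and $\|h_\rho-H\|\le C\tau$.
As $\deg H\le4N$, parts (ii) and (i) of Lemma~\ref{le:bound} give
\[
 h-h_\rho+3\rho\in\MM_r,\qquad h_\rho-H+Cr^{n/2}\tau\in\MM_r .
\]
Adding the last three inclusions yields $f+5\rho+C\tau(\Omega+r^{n/2})\in\MM_r$.
Finally $\tau\le Cr^n\exp(-cC_3\log^\kappa r)$, so the last term is at most $\rho$ once $C_3$ is large enough.
\end{proof}

\begin{remark}
The separation argument of Corollary~\ref{cor:moments} also applies to the polynomials modulo constants with the norm $\Lip$.
So every pseudo-moment functional $L$ of degree $r$ is within $C\log^\kappa r/r$ of a probability measure on $S$, in the Wasserstein-1 distance restricted to test polynomials of degree at most $r/(C\log r)$.
The non-negative function $y\mapsto L(K_y)$ is the counterpart of the Fej\'er approximation in \cite{CHKW22}, and \eqref{eq:far} bounds it off a neighbourhood of $S$.
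\end{remark}

\section{A worst case example}\label{sec:lower}

We show that both rates in Theorem~\ref{thm:main} are attained.
Let $n=3$, $f=z$ and
\begin{equation}\label{eq:example}
 g_1=x,\qquad g_2=y,\qquad g_3=z\,(xy+z^{12}),\qquad g_4=1-x^2-y^2-z^2 .
\end{equation}
If $x,y\ge0$ and $z<0$, then $g_3<0$.
Hence $S$ is the part of the unit ball in the non-negative octant, $f_{\min}=0$, and \eqref{eq:arch} holds.

We shall place a functional at height $z=-\eps$ that violates the constraints only slightly, and hide the violation behind a small multiple of a measure on $S$.
Let $\mu$ be the uniform probability measure on $[0,\frac12]^3\subset S$.
Let $|q|_\eps$ be the maximum of $|q|$ on the complex polydisc $|x|,|y|,|z|\le\eps$.

\begin{lemma}\label{le:dom}
Let $0<\eps\le\frac12$, $\deg q\le r$ and $I\subseteq\{1,2,3,4\}$.
Then
\[
 |q|_\eps^2\le\Gamma\int g_Iq^2\diff\mu,\qquad\Gamma=4\eps^{-6}(r+2)^6\,\mathrm{e}^{48(r+1)\sqrt\eps}.
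\]
\end{lemma}
\begin{proof}
With the Legendre polynomials $P_j$, the functions $\sqrt{2j+1}\,P_j(4t-1)$ are orthonormal for the uniform probability measure on $[0,\frac12]$.
For complex $|t|\le\eps$ and $\zeta=4t-1$, Laplace's integral \cite[(4.8.10)]{Sze75} gives
\[
 |P_j(\zeta)|\le\big(|\zeta|+|\zeta^2-1|^{1/2}\big)^j\le(1+8\sqrt\eps)^j .
\]
The polynomial $p=xyz\,q$ has degree at most $r+1$ in each variable.
Expanding it in the product basis and using the Cauchy--Schwarz inequality, we find
\[
 |p|_\eps^2\le(r+2)^6\,\mathrm{e}^{48(r+1)\sqrt\eps}\int p^2\diff\mu .
\]
The maximum principle gives $|q|_\eps=\eps^{-3}|p|_\eps$, and $g_I\ge(xyz)^2/4$ on $[0,\frac12]^3$.
\end{proof}

For the preordering, a point evaluation will suffice.
For the quadratic module, we use a functional that regards $x$, $y$ and $-xy$ as positive at the same time.
This sign pattern is that of the semiorderings in the example of Jacobi and Prestel \cite{JP01}.
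Rapidly growing sequences are a classical source of positive functionals without a representing measure \cite{Fri85}.

\begin{lemma}\label{le:pseudo}
Let $0<\eps\le1/256$, let $D\ge0$ be the largest integer with $16^{2D+2}\le1/\eps$, and put $g_0=1$.
There is a linear functional $L_0$ on $\R[x,y,z]$ with $L_0(1)=1$, $L_0(z)=-\eps$ and
\[
 L_0(g_iq^2)\ge-32\,\eps^{3(D+1)}\,|q|_\eps^2\qquad\text{for all }q\in\R[x,y,z]\text{ and }i=0,\dots,4 .
\]
\end{lemma}
\begin{proof}
For $\alpha\in\N_0^2$ put $a_\alpha=\eps^{6(\alpha_1+\alpha_2)}16^{\alpha_1^2+\alpha_2^2}$.
Let $s_\alpha=-1$ if $\alpha_1$ and $\alpha_2$ are both odd, and $s_\alpha=1$ otherwise.
Define $\Lambda$ on $\R[x,y]$ by $\Lambda(x^{\alpha_1}y^{\alpha_2})=s_\alpha a_\alpha$.
The parallelogram law gives
\[
 a_{\beta+\beta'+\alpha}=16^{-|\beta-\beta'|^2}\sqrt{a_{2\beta+\alpha}\,a_{2\beta'+\alpha}},
\]
and $\sum_{\beta\in\Z^2\setminus\{0\}}16^{-|\beta|^2}\le\frac13$.
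For $p=\sum_\beta p_\beta x^{\beta_1}y^{\beta_2}$ and $N_\alpha=\sum_\beta p_\beta^2\,a_{2\beta+\alpha}$, diagonal dominance therefore yields
\begin{equation}\label{eq:diag}
 \tfrac23N_\alpha\le s_\alpha\,\Lambda\big(x^{\alpha_1}y^{\alpha_2}p^2\big)\le\tfrac43N_\alpha .
\end{equation}

Write $\tilde q=q(\cdot,\cdot,-\eps)$ for $q\in\R[x,y,z]$.
We claim that
\begin{equation}\label{eq:low}
 \Lambda(\tilde g_ip^2)\ge0\qquad\text{if }\deg p\le D,\quad i=0,\dots,4 .
\end{equation}
For $i=0,1,2$ this is contained in \eqref{eq:diag}.
For $\tilde g_3=\eps(-xy-\eps^{12})$ it follows from \eqref{eq:diag} and $N_{(1,1)}\ge256\,\eps^{12}N_{(0,0)}$.
For $\tilde g_4=1-\eps^2-x^2-y^2$ it follows from \eqref{eq:diag} and
\[
 N_{(2,0)},\ N_{(0,2)}\le\eps^{12}16^{8D+4}N_{(0,0)}\le\eps^8N_{(0,0)} .
\]

Let $\Pi$ delete all monomials of degree greater than $2D+2$, and set $L_0(q)=\Lambda(\Pi\tilde q)$.
Then $L_0(1)=1$ and $L_0(z)=-\eps$.
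Given $q$, let $p$ be the part of $\tilde q$ of degree at most $D$.
Since $\deg\tilde g_i\le2$, we have
\[
 L_0(g_iq^2)=\Lambda(\tilde g_ip^2)+\Lambda(\Pi h),\qquad h=\tilde g_i\,(\tilde q^{\,2}-p^2).
\]
The first term is non-negative by \eqref{eq:low}, and all monomials of $h$ have degree greater than $D$.
We estimate the second term in the submultiplicative norm $\|h\|_*=\sum_\alpha|h_\alpha|(\eps/2)^{\alpha_1+\alpha_2}$.
Cauchy's estimates give $\|p\|_*\le\|\tilde q\|_*\le4|q|_\eps$.
As $\|\tilde g_i\|_*\le1$, it follows that $\|h\|_*\le32|q|_\eps^2$.
If $j=\alpha_1+\alpha_2$ satisfies $D<j\le2D+2$, then $a_\alpha\le\eps^{6j}16^{(2D+2)j}\le\eps^{5j}$.
Hence $a_\alpha(2/\eps)^j\le\eps^{3(D+1)}$, and so $|\Lambda(\Pi h)|\le\eps^{3(D+1)}\|h\|_*$.
\end{proof}

\begin{thm}\label{thm:lower}
For $f=z$, the constraints \eqref{eq:example}, both choices of $(\MM,\kappa)$ and all sufficiently large $r$,
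\[
 \frac1{5000}\left(\frac{\log^\kappa r}{r}\right)^2\le f_{\min}-f_r\le C\left(\frac{\log^\kappa r}{r}\right)^2 .
\]
\end{thm}
\begin{proof}
The upper bound is Theorem~\ref{thm:main}.
For the lower bound put $\eps=(\log^\kappa r/(50r))^2$.
We choose a functional $L_0$ with $L_0(1)=1$ and $L_0(z)=-\eps$ such that
\[
 L(p)=L_0(p)+\eps\int p\diff\mu
\]
is non-negative on $\MM_r$.
This suffices, because then
\[
 f_r\le\frac{L(z)}{L(1)}=\frac{-\eps+\eps/4}{1+\eps}\le-\frac\eps2 .
\]

For $\MM=\TT$, let $L_0$ be the evaluation at $(0,0,-\eps)$.
Every $g_I$ is at least $-\eps^{13}$ at this point.
For $\deg q\le r$, Lemma~\ref{le:dom} gives
\[
 L(g_Iq^2)\ge(\eps-\eps^{13}\Gamma)\int g_Iq^2\diff\mu .
\]
For $r\ge24$ we have $48(r+1)\sqrt\eps\le\log r$.
Thus $\eps^{12}\Gamma\le4\eps^6(r+2)^6r\to0$, and $L\ge0$ on $\TT_r$ for large $r$.

For $\MM=\QQ$, take $L_0$ from Lemma~\ref{le:pseudo}.
For $\deg q\le r$ and $i=0,\dots,4$, we obtain
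\[
 L(g_iq^2)\ge\big(\eps-32\,\eps^{3(D+1)}\Gamma\big)\int g_iq^2\diff\mu .
\]
Now $\log(1/\eps)=(2+o(1))\log r$, and therefore
\[
 \log\Gamma=(0.96+o(1))\log^2r,\qquad
 3(D+1)\log\frac1\eps=\Big(\frac{6}{\log16}+o(1)\Big)\log^2r .
\]
Since $6/\log16>2$, the bracket is positive for large $r$.
Hence $L\ge0$ on $\QQ_r$.
\end{proof}

\section{Summary and outlook}

The worst case error of the moment-SOS hierarchy has the exact order $\log^4r/r^2$ for Archimedean quadratic modules and $\log^2r/r^2$ for preorderings of compact sets.
Degenerate constraints never change the power of $r$ in these bounds.
They can produce the logarithms, even for a linear objective on a convex body.

Our constants come from the Positivstellensatz and are not explicit.
They do not improve the explicit bounds known for the sphere, the box, the ball and the simplex.
It remains to quantify them in terms of the dimension and the constraints, and to decide under which constraint qualifications the logarithms disappear.

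\end{document}
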